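\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{section}

\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ms}{\mathscr}
\newcommand{\sm}{\smallsetminus}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Fqbar}{\ov{\mathbb F_q}}
\newcommand{\OO}{\mc O}
\newcommand{\g}{\wh{\mf g}}
\newcommand{\m}{\mf m}
\newcommand{\Hk}{\on{Hecke}}
\newcommand{\Cht}{\on{Cht}}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Rep}{\on{Rep}}
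\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\Spf}{\on{Spf}}
\newcommand{\dem}{\noindent{\bf Proof. }}
\newcommand{\cqfd}{{\ }\hfill$\square$\vskip 1mm}

\begin{document}

\title[Deforming the cohomology of stacks of shtukas]{Obstructions to deforming the cohomology of stacks of shtukas are local}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the integral cohomology of stacks of shtukas of arbitrary level, localized at a stable residual Langlands parameter, as a module over the global deformation ring. We prove that it lifts along every square zero extension along which the local parameters at the ramified places lift. The lift comes from the determinant line bundle. As a consequence we obtain $R=\mathbb T$, freeness and automorphy lifting theorems for all split semisimple groups and all very good primes $\ell$, with wild ramification allowed. We use no Taylor--Wiles places and no adequacy condition.
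\end{abstract}

\maketitle

\section*{Introduction}

Fix a curve $X$ over $\Fq$, smooth, projective and geometrically connected, and a split semisimple group $G\neq 1$ over $\Fq$. Fix a prime $\ell\nmid q$ which is very good for $G$. This means that $\ell\nmid n+1$ for factors of type $A_n$, $\ell>2$ for the other classical factors, $\ell>3$ for the exceptional ones and $\ell>5$ for $E_8$. There is no condition on the characteristic of $\Fq$. Let $E/\mathbb Q_\ell$ be a large enough finite extension, with ring of integers $\OO$, uniformizer $\varpi$ and residue field $k$. We write $\wh G$ for the dual group over $\OO$, $Z$ for its center and $\g$ for its Lie algebra.

Let $N$ be a finite subscheme of $X$ and $U=X\sm N$. Let $\Gamma$ be the fundamental group of $U$, $\Gamma^0$ its geometric part, and $\Gamma_v$ the local Galois group at $v\in N$. We call a parameter $\ov\sigma:\Gamma\to\wh G(k)$ \emph{stable} if $\ov\sigma(\Gamma^0)$ lies in no proper parabolic subgroup of $\wh G_{\ov k}$ and has schematic centralizer $Z$. We fix such a $\ov\sigma$. Let $R$ be its universal deformation ring, with no local condition, and $\sigma:\Gamma\to\wh G(R)$ a universal deformation. Let $R_N$ be the completed tensor product of the framed deformation rings of the $\ov\sigma|_{\Gamma_v}$, $v\in N$. It maps to $R$.

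The excursion operators of V.~Lafforgue (\cite{vincent}, \cite{integral}) act on $C=C_c(\Bun_{G,N}(\Fq),\OO)$. The completion $M_0$ of $C$ at $\ov\sigma$ is an $R$-module, which governs the cohomology of all stacks of shtukas at $\ov\sigma$ (Proposition \ref{prop-block}). For a subgroup $K\subset G(\OO_N)$ and a representation $\tau$ of $K$ on a finite free $\OO$-module, we put
$$M=(M_0\otimes\tau)_K .$$
We always assume that $M$ is torsion free. This is automatic if $\tau$ is trivial, or if the stabilizers of $K$ on $\Bun_{G,N}(\Fq)$ have order prime to $\ell$.

\medskip

Zhu conjectures (\cite{zhu}) that the cohomology of stacks of shtukas, viewed as a sheaf on the stack of global parameters, is pulled back from the stacks of local parameters. For $N=\emptyset$ and $\ov{\mathbb Q}_\ell$-coefficients, Gaitsgory and Raskin prove a form of this in \cite{GR}, under restrictions on the characteristic. With integral coefficients the available tool is Taylor--Wiles patching. It was carried out for general $G$ by B\"ockle, Harris, Khare and Thorne (\cite{BHKT}) and extended by Whitmore (\cite{whitmore}). It needs the image of $\ov\sigma$ to be abundant or adequate. These conditions include the vanishing of the $H^1$ of the image with coefficients in $\g^*$, which stability does not imply: it fails for $\on{SL}_2(\mathbb F_5)\subset \on{SL}_2$ and for the principal $\on{PSL}_2(\mathbb F_{61})\subset E_8$.

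\medskip

In Section 1 we describe the cohomology at $\ov\sigma$, starting from the smoothness theorem of Xue (\cite{smooth}). In Section 2 we make a local computation with the determinant line bundle.

In Sections 3--4 we prove the following infinitesimal form of the principle that $M$ comes from the local parameters. It holds for every level.

\begin{thm}[Theorem \ref{thm-local}]\label{thm-local-intro}
Let $\wt R\to R$ be a surjection of complete noetherian local $\OO$-algebras whose kernel $\mf j$ has square zero. Suppose that $\sigma|_{\Gamma_v}$ lifts to $\wh G(\wt R)$ for every $v\in N$. Then there is an $\wt R$-module $M'$ such that $M'/\mf jM'\simeq M$ and $\mf j\otimes_RM\to\mf jM'$ is bijective.
\end{thm}

Here is the mechanism. We add one paw carrying the cone of the Chern class of the determinant bundle, and integrate over the position of this paw. Excursion operators act on the result in two ways, according as their paws are placed after or before the new one. The partial Frobenius morphism shows that the two actions differ by the Frobenius automorphism of $\Gamma^0$. A residue computation along the diagonals shows that they differ by the universal derivation. Comparing the two answers, we find how the equations of $R$ act.

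\medskip

In Section 5 we deduce

\begin{thm}[Theorem \ref{thm-free} and Corollary \ref{cor-lifting}]\label{thm-free-intro}
Suppose $M\ne0$. Let $\Spec R_N'$ be a union of irreducible components of $\Spec R_N$ containing the local parameters of all the eigenforms in $M\otimes\ov E$, and let $R'=R\otimes_{R_N}R_N'$. Suppose that $M$ has finite flat dimension over $R_N'$, for instance that $R_N'$ is regular. Then $M$ is free over $R'$. Hence $R'$ is the algebra of excursion operators on $M$, and every point of $R'[1/\ell]$ is the parameter of a cusp form, with a multiplicity independent of the point.
\end{thm}

For example, if $H^0(\Gamma_v,\g_k^*(1))=0$ for all $v\in N$, then $M$ is free over $R$ for all $K$ and $\tau$.

\medskip

The idea of controlling the differentials of $R$ by geometric classes goes back to Flach (\cite{flach}) and to Mazur (see \cite{EM}). Section 1 adapts a construction of Drinfeld explained in \cite{LZ}. The class used in Section 2 is the one familiar from the derived Satake equivalence (\cite{BF}); other commutation relations along the diagonal are studied in \cite{liu}. The freeness criterion of Section 5 is a variant of results of Auslander, Ding and Solberg (\cite{ADS}) and of Brochard (\cite{brochard}). The new point is Proposition \ref{prop-key}, which supplies from geometry the first order part of a patched module.

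These results fall short of the conjecture of Zhu. We do not compute the rank of $M$, we deform only to first order, and we do not treat residual parameters which are not stable or groups which are not split.

\section{The cohomology at a stable parameter}

The goal of this section is Proposition \ref{prop-block}. We work over $\Fqbar$ and trivialize Tate twists. We put $\ov U=U_{\Fqbar}$, fix a base point $\ov x$, and write $\wt U$ for the universal covering of $\ov U$. Since $\ov\sigma$ is stable, $\ov U\ne\mathbb P^1$, so $\wt U$ is acyclic. Since $\ell$ is very good, $Z$ is \'etale over $\OO$ and $\g\simeq\g^*$. We take $E$ so large that $Z$ is constant. The letter $\Lambda$ denotes a finite quotient of $\OO$.

\subsection{Reminders on stacks of shtukas}

\sssec{}
For a finite set $I$, let $\Hk_I$ be the local Hecke stack over $X^I$, and $\Rep(\wh G^I)$ the category of representations on finite free $\OO$-modules. The geometric Satake functor $W\mapsto\mc S_{I,W}$ is fully faithful and compatible with fusion, and its values are universally locally acyclic and perverse relative to $X^I$ (\cite{MV}, \cite{vincent} Th\'eor\`eme 1.17, \cite{integral} Section 1).

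Complexes $\ms K$ on $\Hk_I$ and $\ms K'$ on $\Hk_J$ have a convolution $\ms K\star\ms K'$ on $\Hk_{I\sqcup J}$. We have $\mc S_{I,W}\star\mc S_{J,W'}=\mc S_{I\sqcup J,W\boxtimes W'}$. Where the paws in $I$ avoid the paws in $J$, there is a canonical isomorphism
$$\theta:\ms K\star\ms K'\simeq\ms K'\star\ms K .$$

\sssec{}
Let $\epsilon:\Cht_{G,N,I}\to\Hk_I$ and $\mf p:\Cht_{G,N,I}\to\ov U^I$ be the usual morphisms. For $\ms K$ constructible with bounded support, put
$$\mc H(\ms K)=R\mf p_!\,\epsilon^*(\ms K\otimes^L\Lambda),\qquad \mc H_{I,W}=\mc H(\mc S_{I,W}).$$
These are complexes of \'etale sheaves on $\ov U^I$, obtained as inductive limits over the Harder--Narasimhan truncations. The group $G(\OO_N)$ acts on them, and on all that we construct from them. The partial Frobenius morphism on iterated shtukas (\cite{vincent} Sections 3 and 4.3) gives, for any $\ms K$, an isomorphism
\begin{equation}\label{eq-frob}
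\on{Frob}_I^*\,\mc H(\ms K\star\mc S_{I,W})\simeq\mc H(\mc S_{I,W}\star\ms K).
\end{equation}
It is functorial in $W$, compatible with fusion in $I$, and equal to the identity for $I=\emptyset$.

We consider only those $W$ on which the diagonal $Z$ acts trivially, since the other isotypic components have no shtukas.

\sssec{}\label{sssec-xue}
We use two theorems of Xue.
\begin{itemize}
\item[(a)] The sheaves $\mc H^j_{I,W}$ are ind-smooth, and the partial Frobenius morphisms make their fibers into representations of $\on{Weil}(U)^I$. In particular they become constant on $\wt U^I$.
\item[(b)] $C$ is of finite type over the spherical Hecke algebra at any place of $U$.
\end{itemize}
Statement (a) is the main theorem of \cite{smooth}, in its version with torsion coefficients (for integral coefficients see \cite{integral} Sections 7--8 and \cite{EX}). Statement (b) is in \cite{integral} Section 5.

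\sssec{}\label{sssec-c}
The complex $\mc H_\emptyset$ is the homology of the groupoid $\Bun_{G,N}(\Fq)$. So $\mc H^0_\emptyset=C\otimes\Lambda$ and $\mc H^j_\emptyset=0$ for $j>0$. An automorphism of order $\ell$ of a $G$-bundle is nontrivial on every fiber, so the $\ell$-parts of the automorphism groups have bounded order. We fix $c$, independent of $\Lambda$, such that $\varpi^c$ kills $\mc H^j_\emptyset$ for all $j<0$.

\subsection{Reminders on excursion operators}

\sssec{}\label{sssec-system}
Let $\Pi$ be a group. A \emph{$\Pi$-system} in an $\OO$-linear additive category is a family of $\OO$-linear functors $W\mapsto F_{I,W}$ from $\Rep(\wh G^I)$ to objects with an action of $\Pi^I$, with transitive equivariant fusion isomorphisms for all maps $I\to J$. The underlying object $F_W$ depends only on the restriction of $W$ to the diagonal $\wh G$.

Let $\ms A=\OO[\wh G^\Pi]$, with the action of $\wh G$ by conjugation. Every equivariant $\ms A$-linear map $\ms A\otimes W\to\ms A\otimes W'$ induces a map $F_W\to F_{W'}$, as follows. It comes from a map $u:W\to\OO[\wh G^J]\otimes W'$ for a finite family $(\gamma_j)_{j\in J}$ in $\Pi$. Let $\wh G^{J\sqcup\{0\}}$ act on the target by $(hf)((g_j))=h_0f((h_0^{-1}g_jh_j))$. Then apply $u$, the element $((\gamma_j),1)$, and evaluation at $1$, in this order.

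By functoriality and fusion, this construction respects sums and compositions. For $W\in\Rep(\wh G^I)$, it sends the tautological automorphism $(g_{\gamma_i})_{i\in I}$ to the action of $(\gamma_i)_{i\in I}$ (cf. \cite{vincent} Section 10, \cite{LZ}). In particular $\ms A^{\wh G}$ acts on the whole system. For $\Pi=\Gamma^0$ we denote this algebra by $\ms B$, and by $\m$ its maximal ideal defined by $\ov\sigma$.

\sssec{}\label{sssec-P}
Let $P$ be the universal deformation ring of $\ov\sigma|_{\Gamma^0}$. Stability gives $H^0(\ov U,\g_k)=0$. By duality, the cohomology of $\g_k\simeq\g_k^*$ on $\ov U$, with or without compact support, is concentrated in degree $1$. So $P$ is a power series ring over $\OO$ in $d=\dim H^1(\ov U,\g_k)$ variables, and
$$H=H^1(\ov U,\g^*\otimes P)$$
is a free $P$-module of rank $d$. For a discrete $P$-module $L$ we have
\begin{equation}\label{eq-H}
R\Gamma(\ov U,\g^*\otimes L)=L\otimes_PH[-1],\qquad R\Gamma_c(\ov U,\g\otimes L)=\Hom_P(H,L)[-1].
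\end{equation}
A class $a\in H^1_c(\ov U,\g\otimes L)$ defines, through its image in $H^1$, a derivation $\partial_a:P\to L$. Let $\delta:P\to H$ be the derivation such that $\partial_a=a\circ\delta$ for all $a$.

The Frobenius morphism of $\ov U$ and the choice of a path give an automorphism $\varphi$ of $\Gamma^0$. It induces compatible automorphisms $\varphi$ of $\ms B$ and $P$. Deformations have no automorphisms, so
$$R=P/(\varphi(b)-b,\ b\in P).$$

\subsection{Localization at $\m$}

\begin{lem}\label{lem-block}
The image of $\ms B$ in $P$ is dense. Let $F$ be a $\Gamma^0$-system of $\Lambda$-modules whose actions have open stabilizers. Then $F_{\emptyset,\m}$ is a discrete $P$-module, and
$$F_{I,W,\m}\simeq F_{\emptyset,\m}\otimes W$$
as systems, where $(\Gamma^0)^I$ acts on the right hand side by the universal deformation.
\end{lem}
\dem
Choose $\gamma_1,\dots,\gamma_m\in\Gamma^0$ whose images generate $\ov\sigma(\Gamma^0)$, and such that no nonzero continuous cocycle with values in $\g_k$ vanishes on all of them. The orbit of $(\ov\sigma(\gamma_i))$ in $\wh G^m_k$ is closed and its stabilizer in $\wh G/Z$ is trivial. Put $B_0=\OO[\wh G^m]^{\wh G}$. Then $\wh G^m\to\Spec B_0$ is a $\wh G/Z$-torsor near the image of this orbit (see \cite{BHKT} Section 3). Let $B$ be the completion of $B_0$ at this point. Choose a section over $B$ through $(\ov\sigma(\gamma_i))$, and normalize the universal deformation to lie on this section. By the choice of the $\gamma_i$, the map $B\to P$ is surjective. This gives the first assertion.

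Let $\Sigma\subset\Spec(\ms A\otimes_{B_0}B)$ be the inverse image of the section. After the flat base change $B_0\to B$, the equivariant maps $\ms A\otimes W\to\ms A\otimes W'$ become all the matrices with entries in $\OO[\Sigma]$. By \ref{sssec-system}, $L=F_{\emptyset,\m}\otimes_{B_0}B$ is an $\OO[\Sigma]$-module and $F_{I,W,\m}\otimes_{B_0}B=L\otimes W$. The group $(\Gamma^0)^I$ acts through the tautological points $\rho(\gamma)\in\wh G(\OO[\Sigma])$.

Let $T$ be the quotient of $\OO[\Sigma]$ by the annihilator of a finite subset of $L$, and suppose $T\neq0$. Taking $W=V\boxtimes V^*$ with $V$ faithful, we see that $\rho:\Gamma^0\to\wh G(T)$ is a homomorphism with open kernel. A finite group has only finitely many closed conjugacy classes of homomorphisms to $\wh G_{\ov k}$ (\cite{martin}). So the maximal ideal of $B$ is nilpotent in $T$. It follows that $L=F_{\emptyset,\m}$, similarly with paws, and that $T$ is of finite type over $\Lambda$. Moreover $T$ embeds in $T_\m$. By the choice of the $\gamma_i$, the maximal ideal of $B$ generates that of $T_\m$. Thus $T$ is local artinian with residue field $k$, and $\rho$ comes from a unique map $P\to T$. These maps are compatible when the finite subset grows.
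\cqfd

\begin{prop}\label{prop-block}
Let $L=(C\otimes\Lambda)_\m$.
\begin{itemize}
\item[(1)] $\mc H^j_{I,W,\m}$ is zero for $j>0$, is killed by $\varpi^c$ for $j<0$, and is the smooth sheaf $L\otimes W$ for $j=0$.
\item[(2)] $L$ is an $R$-module, finite and free over $\Lambda$, and $M_0\otimes\Lambda$ is a direct summand of $L$. In particular $M_0$ is an $R$-module, finite and free over $\OO$.
\end{itemize}
\end{prop}
\dem
(1) follows from \ref{sssec-xue} (a), \ref{sssec-c} and Lemma \ref{lem-block}.

(2) $L$ is flat over $\Lambda$, hence free. The construction in the proof of Lemma \ref{lem-block} applies also with $\Pi=\on{Weil}(U)$. It extends $\rho$ to a homomorphism from $\on{Weil}(U)$ to the points of $\wh G$ in a commutative subring of $\End(L)$. So $\varphi(b)=b$ on $L$, and $L$ is an $R$-module. By stability, $\rho$ and $\sigma$ differ on a Frobenius element by a point of $Z$. Therefore all the excursion operators of $\on{Weil}(U)$ act on $L$ through $R\otimes\OO[Z]=\prod_{z\in Z(k)}R$. They include the Hecke operators (\cite{vincent} Proposition 6.2). By \ref{sssec-xue} (b), $L$ is of finite type over $R$. It is also discrete, hence finite. The summand $z=1$ is $M_0\otimes\Lambda$.
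\cqfd

\section{The determinant line bundle and the Casimir element}

This section is local, and the coefficients are $\OO$. Its goal is Proposition \ref{prop-e}.

\subsection{The commutator of a class of degree two}

\sssec{}\label{sssec-omega}
Let $V,V'$ be representations of $\wh G/Z$ and $u:\mc S_V\to\mc S_{V'}[2]$ a morphism on $\Hk_{\{0\}}$. Choose a distinguished triangle
$$\mc S_{V'}[1]\to\ms K_u\to\mc S_V\xrightarrow{u}\mc S_{V'}[2].$$
For $W\in\Rep(\wh G^I)$, the complexes $\ms K=\ms K_u\star\mc S_{I,W}$ and $\ms K'=\mc S_{I,W}\star\ms K_u$ are both extensions of $\mc S_{V\boxtimes W}$ by $\mc S_{V'\boxtimes W}[1]$.

Let $\Delta_i\subset X^{\{0\}\sqcup I}$ be the divisor $x_0=x_i$, and $j$ the inclusion of the complement of $\bigcup_i\Delta_i$. The cone $\mc C_I$ of $\OO\to Rj_*\OO$ lies in degrees $\ge1$, with $\mc C_I^1=\bigoplus_i\OO_{\Delta_i}$ as first cohomology sheaf. By local acyclicity, $Rj_*j^*\ms K'=\ms K'\otimes Rj_*\OO$. So $\theta$ defines a morphism
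\begin{equation}\label{eq-r}
\ms K\to\ms K'\otimes Rj_*\OO\to\ms K'\otimes\mc C_I .
\end{equation}
For the relative perverse $t$-structure (\cite{HS}), its source lies in degrees $\le0$ and its target in degrees $\ge0$. Hence it factors uniquely as
\begin{equation}\label{eq-factor}
\ms K\to\mc S_{V\boxtimes W}\xrightarrow{(\omega_i)}\bigoplus_{i\in I}\mc S_{V'\boxtimes W}|_{\Delta_i}\to\ms K'\otimes\mc C_I .
\end{equation}
By full faithfulness, $\omega_i$ comes from a linear map $V\otimes W\to V'\otimes W$, functorial in $W$. When $I$ is a singleton we write it $\omega_W(u)$.

\begin{lem}\label{lem-leibniz}
{\rm(1)} The map $\omega_W(u)$ is compatible with composing $u$ on either side with morphisms of representations, and with replacing $u$ by $u\star\on{Id}_{\mc S_{V''}}$ (convolution at the paw $0$).

{\rm(2)} There is an element $\omega(u)\in(\Hom(V,V')\otimes\g)^{\wh G}\otimes E$ such that, for all $I$, $W$ and $i$, the map $\omega_i$ is the action of $\omega(u)$, where $\g$ acts on $W$ through the $i$-th factor.
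\end{lem}
\dem
(1) A commutative square between two morphisms $u$ extends to a morphism of triangles, and $\theta$ is functorial. We conclude by the uniqueness of (\ref{eq-factor}). This also shows that $\omega_W(u)$ is independent of the chosen triangle. For the last point, take the cone $\ms K_u\star\mc S_{V''}$ and note that $\theta$ for the pair $(\mc S_{V''},\mc S_W)$ extends across the diagonal.

(2) If $W=\boxtimes W_i$, then $\omega_i=\omega_{W_i}(u)\otimes1$, as one sees on the open part of $\Delta_i$ where the other paws avoid $x_0$. Now restrict (\ref{eq-r}) for $I=\{1,2\}$ to $x_1=x_2$. The base change morphism $\mc C_{\{1,2\}}|_{x_1=x_2}\to\mc C_{\{1\}}$ is the sum on the first cohomology sheaves. Therefore
$$\omega_{W_1\otimes W_2}(u)=\omega_{W_1}(u)\otimes1+1\otimes\omega_{W_2}(u).$$
A tensor derivation of the fiber functor is an element of the Lie algebra. This gives $\omega(u)$, and the assertion for external products. Any $W$ embeds in an external product.
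\cqfd

\subsection{The determinant line bundle}

\sssec{}\label{sssec-index}
A simple adjoint group for which $\ell$ is very good has a Weyl module whose highest weight is a multiple of a fundamental weight and whose Dynkin index is prime to $\ell$. Indeed:
\begin{itemize}
\item For the exceptional types, the adjoint representation has index $8,18,24,36$ or $60$.
\item For $\mf{so}_r$, the representations $\wedge^2$ and $\on{Sym}^2_0$ have indices $2(r-2)$ and $2(r+2)$.
\item For $\mf{sp}_{2r}$, the representations $\on{Sym}^2$ and $\wedge^2_0$ have indices $2r+2$ and $2r-2$.
\item For $\mf{sl}_r$, the representation $\on{Sym}^a$ has index $\binom{a+r}{r+1}$. Take $a$ divisible by $r$, with $a+r\equiv-1$ modulo a large power of $\ell$.
\end{itemize}
The trace form of such a module is perfect on the cocharacter lattice tensored with $\mathbb Z_\ell$, because the invariant form of index one is.

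\begin{prop}\label{prop-e}
There is a morphism $e:\mc S_{\mathbf 1}\to\mc S_{\g^*}[2]$ such that $\omega(e)\in\g^*\otimes\g$ is the identity of $\g$.
\end{prop}
\dem
Since $\g$ is the sum of its simple factors, we may treat one factor at a time. Let $\varrho$ be a representation of a simple factor of $G^{\rm ad}$, and $V$ a representation of the corresponding factor of $\wh G/Z$, both as in \ref{sssec-index}. Let $\kappa=\sum\chi\otimes\chi$, summed over the weights of $\varrho$. Let $\ms L$ be the line bundle on $\Hk_{\{0\}}$ given by the relative determinant of the two lattices defined by $\varrho$. Let $u:\mc S_V\to\mc S_V[2]$ be the product with $c_1(\ms L)$. We can take $\ms K_u=\mc S_V\otimes\pi_!\pi^!\OO$, where $\pi$ is the $\mathbb G_m$-torsor of $\ms L$.

\medskip
Step (1): the highest weight line. Let $\lambda$ be the highest weight of $V$, and $W$ a Weyl module of highest weight $\mu$. Pull back (\ref{eq-r}) along the section $X^2\to\Hk_{\{0,1\}}$ given by the divisor $\lambda x_0+\mu x_1$. This section lies in the open stratum, over which both convolution morphisms are isomorphisms. So $\ms K$ and $\ms K'$ become, up to shift, the complexes $\pi_!\pi^!\OO$ of two line bundles on $X^2$, and $\theta$ comes from an isomorphism between these line bundles away from the diagonal.

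A weight $\chi$, with $s=\langle\chi,\lambda\rangle$ and $t=\langle\chi,\mu\rangle$, contributes the isomorphism
$$\det\big(\OO_X(sx_0):\OO_X\big)\simeq\det\big(\OO_X(sx_0+tx_1):\OO_X(tx_1)\big),$$
which has order $st$ along the diagonal. The total order is $\kappa(\lambda,\mu)$. A unit $f$ acts on $\pi_!\pi^!\OO=\OO\oplus\OO[1]$ through its Kummer class, whose residue is the order of $f$. So $\omega_W(u)$ acts on the line of weight $\lambda+\mu$ in $V\otimes W$ by $\pm\kappa(\lambda,\mu)$.

\medskip
Step (2): the whole of $\omega(u)$. The multiplicity of the adjoint representation in $\End(V_E)$ is the number of simple coroots not orthogonal to $\lambda$ (\cite{PRV}), which is one. So $\omega(u)$ is a multiple of the image of the invariant element $\Omega\in\g_E\otimes\g_E$ with Cartan component $\kappa$. This element acts on the highest weight line by $\kappa(\lambda,\mu)$. By Step (1), $\omega(u)=\pm\Omega$.

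\medskip
Step (3): let $e$ be the composition
$$\mc S_{\mathbf 1}\to\mc S_{V\otimes V^*}\xrightarrow{u\star\on{Id}}\mc S_{V\otimes V^*}[2]\to\mc S_{\g^*}[2],$$
where the last arrow is dual to $\g\to\End(V)$. By Lemma \ref{lem-leibniz} (1), $\omega(e)$ is, up to sign, the composite of the trace form $\g\to\g^*$ of $V$ and of $\Omega:\g_E^*\to\g_E$. It is a scalar on our simple factor and zero on the others. On the Cartan subalgebra of this factor both maps are isomorphisms over $\OO$, by \ref{sssec-index}. So the scalar is a unit, and we divide $e$ by it.
\cqfd

\section{A first order thickening of the cohomology}

In this section we prove

\begin{prop}\label{prop-key}
There is an exact sequence of $P$-modules
$$0\to M\otimes_PH\to\wt M\to M\to0$$
such that, for every $b\in P$ and every $\wt m\in\wt M$ with image $m\in M$,
\begin{equation}\label{eq-key}
(\varphi(b)-b)\,\wt m=m\otimes\delta b .
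\end{equation}
\end{prop}

Fix $n\ge1$ and take $\Lambda=\OO/\varpi^{n+3c}$. A bar over a $\Lambda$-module or a sheaf denotes reduction modulo $\varpi^n$. We call a group \emph{negligible} if it is killed by $\varpi^{3c}$. A map from a negligible group to a free $\Lambda$-module vanishes modulo $\varpi^n$. When $N\neq\emptyset$ we can take $c=0$, and the reader may ignore this point. We keep the notation $L$ of Proposition \ref{prop-block}.

\subsection{Two actions of the excursion algebra}

\sssec{}
For $e$ as in Proposition \ref{prop-e}, put
$$\mc E_{I,W}=\mc H(\ms K_e\star\mc S_{I,W}),\qquad\mc E'_{I,W}=\mc H(\mc S_{I,W}\star\ms K_e).$$
These are complexes on $\ov U\times\ov U^I$. Write $\mc V_{I,W}=\mc H_{\{0\}\sqcup I,\,\g^*\boxtimes W}$. We have a distinguished triangle
\begin{equation}\label{eq-triangle}
\mc V_{I,W}[1]\to\mc E_{I,W}\to\Lambda\boxtimes\mc H_{I,W}\to ,
\end{equation}
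and the same with $\mc E'$. The isomorphism $\theta$ identifies the two triangles away from the $\Delta_i$.

\sssec{}\label{sssec-spectator}
We first let $\ms B$ act on these complexes. Convolve everything on the right with $\mc S_{J,W'}$, for variable $J$ and $W'$. Since $\wt U$ is acyclic, pullback from a variety $Y$ to $Y\times\wt U^J$ is fully faithful on derived categories, and its image is closed under extensions. By \ref{sssec-xue} (a) and (\ref{eq-triangle}), the pullback of each of our complexes to $\ov U\times\ov U^I\times\wt U^J$ comes from $\ov U\times\ov U^I$. We obtain $\Gamma^0$-systems, indexed by $(J,W')$, in the derived category of $\ov U\times\ov U^I$.

By \ref{sssec-system}, $\ms B$ acts on the terms of both triangles. The action commutes with their arrows, with $\theta$, with functoriality in $W$ and with fusion in $I$. The subscript $\m$ below denotes localization for this action, applied to cohomology sheaves.

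\sssec{}
Let $p:\ov U\times\ov U^I\to\ov U^I$ be the projection. The same argument, applied to $I$, shows that $R^0p_*\mc E_{I,W}$ and $R^0p_*\mc E'_{I,W}$ become constant on $\wt U^I$ and commute with base change. Their fibers at the diagonal point $(\ov x)_{i\in I}$ form two $\Gamma^0$-systems indexed by $(I,W)$.

Since $\mc E_\emptyset=\mc E'_\emptyset$, an element $b\in\ms B$ acts on $H^0(\ov U,\mc E_\emptyset)$ in two ways. The first is the action of \ref{sssec-spectator}. We denote the second by $b'$. By (\ref{eq-frob}), the second system is the first one twisted by $\varphi$. Hence
\begin{equation}\label{eq-b-prime}
b'=\varphi(b).
\end{equation}

\sssec{}
By Proposition \ref{prop-block} and (\ref{eq-H}), the triangle (\ref{eq-triangle}) for $I=\emptyset$ gives an exact sequence
$$H^{-1}(\ov U,\Lambda\boxtimes\mc H_\emptyset)_\m\to L\otimes_PH\to H^0(\ov U,\mc E_\emptyset)_\m\to H^0(\ov U,\Lambda\boxtimes\mc H_\emptyset)_\m\to0 .$$
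The first term is negligible and the last contains $L$. Let $F$ be the inverse image of $L$ in the third term. By Lemma \ref{lem-block} it is a discrete $P$-module. As $L$ is free over $\Lambda$, we get an exact sequence of $P$-modules
\begin{equation}\label{eq-F}
0\to\ov L\otimes_PH\to\ov F\to\ov L\to0 .
\end{equation}
It remains to compute $b'-b$ on $\ov F$.

\subsection{The difference between the two systems}

\sssec{}\label{sssec-N}
Let $p^\circ$ be the restriction of $p$ to the complement of $\bigcup_i\Delta_i$. Put
$$\mc M_{I,W}=\mc H^0_{I,W,\m},\qquad\mc N_{I,W}=R^1p^\circ_*(\mc V^0_{I,W,\m}).$$
By Proposition \ref{prop-block}, purity and (\ref{eq-H}), there is an exact sequence
\begin{equation}\label{eq-gysin}
0\to\mc M_{I,W}\otimes_PH\to\mc N_{I,W}\xrightarrow{(\on{res}_i)}\bigoplus_{i\in I}\g^*\otimes\mc M_{I,W}\to0 ,
\end{equation}
where in the $i$-th summand $\g^*$ is attached to the $i$-th paw. So $\mc N_{I,W}$ is smooth, with fibers free over $\Lambda$. It is the amalgamated sum, over $\mc M_{I,W}\otimes_PH$, of the sheaves obtained by removing a single $\Delta_i$.

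\sssec{}
Let $\mc D_{I,W}$ be the fiber product of $(R^0p_*\mc E_{I,W})_\m$ and $(R^0p_*\mc E'_{I,W})_\m$ over $(R^0p_*(\Lambda\boxtimes\mc H_{I,W}))_\m$. These sheaves form a system, and there is a natural map $h:\mc D_{I,W}\to\mc M_{I,W}$.

Let $(y,y')$ be a local section of $\mc D_{I,W}$. The section $\theta(y)-y'$ of $(R^0p^\circ_*\mc E'_{I,W})_\m$ comes locally from $(R^1p^\circ_*\mc V_{I,W})_\m$. The latter sheaf maps to $\mc N_{I,W}$, because $\mc V^j_{I,W,\m}=0$ for $j>0$. The resulting section of $\mc N_{I,W}$ is well defined up to the image of $(R^{-1}p^\circ_*(\Lambda\boxtimes\mc H_{I,W}))_\m$. The generic fiber of this last sheaf is negligible. Since $\mc N_{I,W}$ is smooth, the ambiguity vanishes modulo $\varpi^n$. We have constructed
$$\nu:\mc D_{I,W}\to\ov{\mc N}_{I,W}.$$
It is functorial in $W$. It is compatible with fusion, where on the right we use base change and restriction morphisms. For $I=\emptyset$ it is the difference $y-y'\in\ov L\otimes_PH$.

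\begin{lem}\label{lem-residue}
We have $\on{res}_i\circ\,\nu=\pm\,\omega_i\circ h$, where $\omega_i:W\to\g^*\otimes W$ is the action of the $i$-th factor of $\g^I$. Here and below, the signs are universal.
\end{lem}
\dem
The target is smooth, so we work at a geometric generic point $(x_i)$ of $\ov U^I$. Consider the boundary map from the $H^0$ of $\mc E'$ on the punctured curve to the local cohomology group $H^1_{x_i}(\mc E')=H^{-1}(\mc E'_{x_i})$. Let $\iota:\mc V^0_{x_i}\to H^{-1}(\mc E'_{x_i})$ be the map given by the triangle.

The boundary of $y'$ is zero, since $y'$ extends across $x_i$. Apply $\mc H$ to (\ref{eq-r}) and (\ref{eq-factor}), and use the projection formula. This shows that the boundary of $\theta(y)$ is $\pm\iota(\omega_ih(y,y'))$. On the other hand, if $\theta(y)-y'$ comes from a class $z$ in the $H^1$ of $\mc V$, its boundary is $\pm\iota(\on{res}_iz)$. After localization the kernel of $\iota$ is a quotient of $\mc H^{-2}_{I,W,\m}$, hence negligible.
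\cqfd

\subsection{Computation of $b'-b$}

\sssec{}\label{sssec-lambda}
Let $A$ be a finite quotient of $P$ through which $P$ acts on $\ov L$, and let $a\in H^1_c(\ov U,\g_A)=\Hom_P(H,A)$. The class $a$ is that of a $\g_A$-torsor $\mc T$ on $\ov U$, trivialized at the boundary. For $x\in\ov U$, the lifts of $a$ to $H^1_c(\ov U\sm x,\g_A)$ are the points of the fiber $\mc T_x$. By Poincar\'e duality each lift is a linear form on $H^1(\ov U\sm x,\g^*_A)$ extending $a$.

From now on we take fibers at the diagonal point. By \ref{sssec-N}, a family $\alpha=(\alpha_i)\in(\mc T_{\ov x})^I$ defines a map
$$\lambda_\alpha:\ov{\mc N}_{I,W}\to\ov L\otimes W$$
extending $1\otimes a$. It has the following properties.
\begin{itemize}
\item[(i)] $\lambda_\alpha\circ\gamma=\gamma\circ\lambda_{\gamma^{-1}\alpha}$ for $\gamma\in(\Gamma^0)^I$, because the duality pairing is a morphism of sheaves.
\item[(ii)] $\lambda_{\alpha+\xi}=\lambda_\alpha\pm\sum_i\langle\xi_i,\on{res}_i\rangle$ for $\xi\in\g_A^I$, because the residue is dual to $\g_A\to H^1_c(\ov U\sm\ov x,\g_A)$.
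\item[(iii)] If all the $\alpha_i$ are equal, $\lambda_\alpha$ is compatible with fusion and functorial in $W$.
\end{itemize}

\begin{lem}\label{lem-derivative}
Let $b\in\ms B$, and let $\wt m\in\ov F$ have image $m\in\ov L$. Then $(b-b')\wt m=\pm\,m\otimes\delta b$.
\end{lem}
\dem
Write $b$ as the excursion operator $\eta\circ\gamma\circ w$, where $W\in\Rep(\wh G^I)$, $\gamma\in(\Gamma^0)^I$, and $w:\mathbf 1\to W$ and $\eta:W\to\mathbf 1$ are invariant under the diagonal $\wh G$. Lift $\wt m$ to $F$, and let $y\in\mc D_{I,W}$ be the image under $w$ of $(\wt m,\wt m)\in\mc D_\emptyset$. Then $h(y)=m\otimes w$ modulo $\varpi^n$, and $\eta\gamma y=(b\wt m,b'\wt m)$.

Take $a$ as in \ref{sssec-lambda}, and $\alpha$ with equal components. Since $\nu(\wt m,\wt m)=0$, property (iii) gives $\lambda_\alpha\nu(y)=0$. Using in turn (iii), (i), then (ii) and Lemma \ref{lem-residue}, we get
\begin{align*}
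(1\otimes a)\big((b-b')\wt m\big)&=\eta\,\lambda_\alpha\,\gamma\,\nu(y)=\eta\,\gamma\,\lambda_{\gamma^{-1}\alpha}\,\nu(y)\\
&=\pm\sum_{i\in I}\eta\,\gamma\,\xi_i\,(m\otimes w),
\end{align*}
where $\xi_i=\gamma_i^{-1}\alpha_i-\alpha_i\in\g_A$ acts through the $i$-th factor.

Let $\sigma_A$ be the deformation over $A$. Its first order deformation defined by $\mc T$ is $\gamma_i\mapsto\sigma_A(\gamma_i)(1\pm\varepsilon\xi_i)$. So the sum above is $\pm(\partial_ab)\,m=\pm(1\otimes a)(m\otimes\delta b)$. As $H$ is free, the maps $1\otimes a$ separate the elements of $\ov L\otimes_PH$.
\cqfd

\medskip
\noindent{\bf Proof of Proposition \ref{prop-key}:}
Change the sign of the first arrow of (\ref{eq-F}) if necessary. By (\ref{eq-b-prime}) and Lemma \ref{lem-derivative}, formula (\ref{eq-key}) holds in $\ov F$ for $b\in\ms B$. By density it holds for $b\in P$.

Pull back (\ref{eq-F}) along $M_0\to\ov L$ and push it out along the projection $\ov L\to M_0/\varpi^n$. We see that the classes satisfying (\ref{eq-key}) form a nonempty subset of the finite group $\on{Ext}^1_{P[K]}(M_0,(M_0/\varpi^n)\otimes_PH)$. The inverse limit over $n$ of these subsets is nonempty. This gives an extension of $M_0$ by $M_0\otimes_PH$, over $P[K]$, satisfying (\ref{eq-key}).

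Now tensor with $\tau$ and take $K$-coinvariants. The sequence remains exact, because $H_1(K,M_0\otimes\tau)$ is torsion and $M\otimes_PH$ is torsion free.
\cqfd

\section{The obstructions are local}

We translate Proposition \ref{prop-key} in terms of the local deformation rings. When $N=\emptyset$, the ring $Q$ below is $P=\OO[[y_1,\dots,y_d]]$, one can take $f_i=\varphi(y_i)-y_i$, and there is nothing to do.

\subsection{A presentation of $R$}

\sssec{}\label{sssec-Q}
Let $\partial$ be the disjoint union of the punctured formal discs at the points of $N(\Fqbar)$. Let $\mc X=\Spf P$, and let $\mc Y$ be the groupoid of deformations of the $\wh G$-local system $\ov\sigma|_\partial$. Frobenius acts on both. The fixed points are $\mc X^\varphi=\Spf R$ and the groupoid $\mc Y^\varphi$ of deformations of $(\ov\sigma|_{\Gamma_v})_{v\in N}$.

The relative deformation theory of the restriction $\mc X\to\mc Y$ is governed by $R\Gamma_c(\ov U,\g\otimes-)$. By (\ref{eq-H}), this morphism is formally smooth of relative dimension $d$, with relative cotangent module $H$. Put
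$$\Spf Q=\mc X\times_{\mc Y}\mc Y^\varphi .$$
Thus $Q$ classifies a deformation $\sigma^0$ on $\ov U$ together with an isomorphism $\beta:\varphi^*\sigma^0|_\partial\simeq\sigma^0|_\partial$ lifting the residual one. Adding framings $t$, we get an isomorphism
\begin{equation}\label{eq-Q}
Q[[t]]\simeq R_N[[y_1,\dots,y_d]],
\end{equation}
where $t$ consists of $\dim\wh G$ variables for each $v\in N$. Each local framed deformation ring is a reduced flat complete intersection of relative dimension $\dim\wh G$ over $\OO$ (\cite{DHKM}). So $Q$ is a complete intersection of dimension $d+1$.

\sssec{}
The projection $\Spf Q\times_{\mc Y}\mc X\to\Spf Q$ is formally smooth of relative dimension $d$. It has two sections, $(\sigma^0,\on{Id})$ and $(\varphi^*\sigma^0,\beta)$. They agree exactly where $\beta$ extends to $\ov U$, that is on $\Spf R$. Choose relative coordinates $z_1,\dots,z_d$ vanishing on the first section. Their differentials form a basis of $H\otimes_PQ$. Let $f_i$ be the pullback of $z_i$ by the second section. Then
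$$R=Q/(f_1,\dots,f_d).$$

\subsection{Lifting the cohomology}

\begin{prop}\label{prop-Q}
There is an exact sequence of $Q$-modules
$$0\to M^d\to\wt M\to M\to0$$
such that $f_i\wt m$ is the image $m$ of $\wt m$, placed in the $i$-th factor of $M^d$.
\end{prop}
\dem
We may suppose $M\neq0$. Take $\wt M$ as in Proposition \ref{prop-key}. Let $\wt T\subset\End_\OO(\wt M)$ be generated by $P$ and by the operators $\wt m\mapsto m\otimes\xi$, for $\xi\in H$. It is a commutative local ring, finite over $\OO$. The latter operators form an ideal $\mf h=H/\on{Ann}(M)H$ of square zero.

Let $s:P\to\wt T$ be the structure map and $\sigma^0$ the corresponding deformation. Let $a\in H^1_c(\ov U,\g\otimes\mf h)=\Hom_P(H,\mf h)$ be the projection. Formula (\ref{eq-key}) says that
$$s\circ\varphi=s+\partial_a .$$
So $\varphi^*\sigma^0$ is the twist of $\sigma^0$ by $a$. Since $a$ has compact support, this twist comes with an isomorphism $\beta$ to $\sigma^0$ over $\partial$. Modulo $\mf h$, $\beta$ is the restriction of the Frobenius structure on $\ov U$.

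The pair $(\sigma^0,\beta)$ defines a map $Q\to\wt T$. It induces the given action of $R$ on $M$ and on $M\otimes_PH$, and it sends $f_i$ to $a(dz_i)$. We identify $M\otimes_PH$ with $M^d$ by the basis $(dz_i)$.
\cqfd

\begin{thm}\label{thm-local}
Let $\wt R\to R$ be a surjection of complete noetherian local $\OO$-algebras whose kernel $\mf j$ has square zero. If $\sigma|_{\Gamma_v}$ lifts to $\wh G(\wt R)$ for every $v\in N$, there is an $\wt R$-module $M'$ with $M'/\mf jM'\simeq M$ and $\mf j\otimes_RM\xrightarrow{\sim}\mf jM'$.
\end{thm}
\dem
The local lifts give an $\wt R$-point of $\mc Y^\varphi$. As $\Spf Q\to\mc Y^\varphi$ is formally smooth, $Q\to R$ lifts to $Q\to\wt R$. Let $j_i\in\mf j$ be the image of $f_i$. Then $\wt R$ is the quotient of the trivial square zero extension $Q\oplus\mf j$ by the elements $f_i-j_i$.

Let $M'$ be the pushout of $\wt M$ along $M^d\to\mf j\otimes_RM$, $(m_i)\mapsto\sum j_i\otimes m_i$. Let $j\in\mf j$ act on $M'$ by $m'\mapsto j\otimes m$, where $m$ is the image of $m'$ in $M$. This makes $M'$ a $(Q\oplus\mf j)$-module. By Proposition \ref{prop-Q} it is killed by the $f_i-j_i$.
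\cqfd

\section{Freeness and automorphy lifting}

\subsection{A freeness criterion}

The following example shows how a first order lift forces $R=\mathbb T$.

\begin{example}
Let $Q=\OO[[y]]$, $f=y(y-\varpi)$ and $M=Q/(y)$. On any extension of $M$ by $M$, $f$ acts as $-\varpi y$. So it cannot induce the identity from the quotient to the submodule.
\end{example}

\begin{lem}\label{lem-free}
Let $Q$ be a noetherian local ring and $f_1,\dots,f_d$ elements of its maximal ideal. Let $M\ne0$ be a $Q/(f)$-module of finite type, of projective dimension at most $d$ over $Q$. Suppose that there is an extension $\wt M$ as in Proposition \ref{prop-Q}. Then $(f_i)$ is a regular sequence and $M$ is free over $Q/(f)$.
\end{lem}
\dem
Let $k$ be the residue field and $(D,\partial)$ a Tate resolution of $k$, that is, a free resolution which is a strictly graded commutative differential $Q$-algebra. Choose $a_i\in D_1$ with $\partial a_i=f_i$. Multiplication by $a_i$ defines an operator $h_i$ of degree $1$ on
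$$T=\on{Tor}^Q_*(M,k)=H_*(M\otimes D).$$
So $T$ is a graded module over the exterior algebra $\bigwedge=\bigwedge_k(h_1,\dots,h_d)$. The connecting map of $\wt M$ has components $\varepsilon_1,\dots,\varepsilon_d:T\to T$, of degree $-1$. If $\wt z\in\wt M\otimes D$ lifts a cycle, then $\partial(a_i\wt z)=f_i\wt z-a_i\partial\wt z$. This gives
$$\varepsilon_jh_i+h_i\varepsilon_j=\delta_{ij}.$$

These relations imply that $T$ is free over $\bigwedge$, by induction on $d$. Indeed $\ker h_1=\on{im}h_1$. The idempotent $\varepsilon_1h_1$ commutes with $h_2,\dots,h_d$ and has image isomorphic to $T/h_1T$. So $T/h_1T$ inherits the same relations for $i,j\ge2$, and is free over $\bigwedge/(h_1)$. Any homogeneous basis of it lifts to a basis of $T$.

Since $T$ lies in degrees $[0,d]$, we conclude that $T=\bigwedge\otimes\,T_0$. Let $\on{Kos}(f)$ be the Koszul complex and $r=\dim T_0$. A minimal system of generators of $M$ gives a morphism $\on{Kos}(f)^r\to M$. After applying $\otimes^L_Qk$ it induces, up to signs, the isomorphism $\bigwedge\otimes\,T_0\to T$. By Nakayama's lemma it is a quasi-isomorphism.
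\cqfd

\subsection{Application to automorphic forms}

\begin{lem}\label{lem-pure}
Let $y$ be a closed point of $\Spec R[1/\ell]$. The local ring of $R[1/\ell]$ at $y$ is a field, and $Q[1/\ell]$ is regular at $y$.
\end{lem}
\dem
Let $\sigma_y$ be the corresponding parameter. Its restriction to $\Gamma^0$ is irreducible, since that of $\ov\sigma$ is. So the Zariski closure of $\sigma_y(\Gamma^0)$ has semisimple neutral component (\cite{weil2} 1.3.9) and finite centralizer. It therefore has finite index in the Zariski closure of $\sigma_y(\Gamma)$. Thus the irreducible constituents of the local system $\g_y$ have determinants of finite order, and $\g_y$ is pure of weight $0$ by \cite{laurent}.

By \cite{weil2}, $H^1(\ov U,\g_y)$ has weights $\ge1$. As $H^0(\ov U,\g_y)=0$, we get $H^1(\Gamma,\g_y)=0$, which is the first assertion. By \cite{weil2} 1.8.1, the inertia invariants of $\g_y^*$ at $v\in N$ have weights $\le0$. So $H^0(\Gamma_v,\g_y^*(1))=0$, and $H^2(\Gamma_v,\g_y)=0$ by local duality. Hence $R_N[1/\ell]$ is regular at the image of $y$. We conclude by (\ref{eq-Q}).
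\cqfd

\begin{thm}\label{thm-free}
Suppose $M\neq0$. Let $R_N'$ be the quotient of $R_N$ by an intersection of minimal primes, such that the support of $M[1/\ell]$ maps into $\Spec R_N'$. Then $M$ is a module over $R'=R\otimes_{R_N}R_N'$. If $M$ has finite flat dimension over $R_N'$, then $M$ is free over $R'$.
\end{thm}
\dem
By (\ref{eq-Q}), the minimal primes of $Q$ correspond to those of $R_N$. So $R_N'$ corresponds to a quotient $Q'=Q/\mf a$ of dimension $d+1$, with
$$Q'[[t]]\simeq R_N'[[y_1,\dots,y_d]],\qquad R'=Q'/(f_1,\dots,f_d).$$

Let $\wt M$ be as in Proposition \ref{prop-Q}. It is finite and free over $\OO$. By Lemma \ref{lem-pure}, $\wt M[1/\ell]$ is supported at regular points of $Q[1/\ell]$. These points lie on $\Spec Q'$, so $\mf a$ vanishes in their local rings. Hence $\mf a$ kills $\wt M$, and Proposition \ref{prop-Q} holds over $Q'$.

If $M$ has finite flat dimension over $R_N'$, it has finite projective dimension over $R_N'[[y_1,\dots,y_d]]$, hence over $Q'$. Since $M$ has depth $1$, the Auslander--Buchsbaum formula bounds this dimension by $\dim Q'-1=d$. Now apply Lemma \ref{lem-free}.
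\cqfd

\begin{cor}\label{cor-lifting}
Suppose that all the hypotheses of Theorem \ref{thm-free} hold. Then $R'$ is reduced, finite and flat over $\OO$, and is the algebra of excursion operators on $M$. Every deformation of $\ov\sigma$ over $\ov{\mathbb Z}_\ell$ whose local restrictions lie on $\Spec R_N'$ is the parameter of a cusp form in $(C\otimes\tau)_K\otimes\ov{\mathbb Q}_\ell$. The eigenspaces of all these deformations have the same dimension.
\end{cor}
\dem
$R'$ embeds in $\End_\OO(M)$, so it is finite and flat. It is reduced by Lemma \ref{lem-pure}. It is the algebra of excursion operators by Lemma \ref{lem-block} and the proof of Proposition \ref{prop-block}.

At each point of $R'\otimes\ov{\mathbb Q}_\ell$, the completion of $(C\otimes\tau)_K\otimes\ov{\mathbb Q}_\ell$ is the fiber of $M$, whose dimension is the rank of $M$ over $R'$. Being finite dimensional, this completion is a direct summand, by \ref{sssec-xue} (b). It consists of compactly supported Hecke-finite functions, and such functions are cuspidal (\cite{vincent} Section 8).
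\cqfd

\end{document}
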